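# Genus two trisections of non-orientable 4-manifolds and the failure of genus additivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Miller and Naylor asked whether every genus two trisection of a non-orientable 4-manifold is standard. We show that such a trisection is standard exactly when the fundamental group is infinite or has order two, and we construct infinitely many that are not. We also show that regular genus characterises $\mathbb{RP}^4$ up to PL homeomorphism within its homeomorphism class. Consequently, trisection genus and regular genus both distinguish $\mathbb{RP}^4$ from all its exotic copies, and neither is additive under connected sum.

## 1. Introduction

All 4-manifolds $M$ are closed and connected. We pass freely between the smooth and PL categories.

A *genus $g$ trisection* [GK, ST, MN] is a decomposition $M=W_1\cup W_2\cup W_3$ in which:

- each $W_i$ is a 4-dimensional 1-handlebody, of genus $k_i$;
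- the pairwise intersections are 3-dimensional handlebodies $A,B,C$ of genus $g$;
- the triple intersection is their common boundary $\Sigma$, so $\chi(\Sigma)=2-2g$.

The pieces may be non-orientable. The least possible $g$ is the *trisection genus* $g(M)$. A trisection is *reducible* if some essential simple closed curve in $\Sigma$ bounds a disc in each of $A,B,C$. We write $\mathcal G(M)$ for the regular genus, normalised as in [BC] and recalled in Section 6.

### The problems and previous results

Lambert-Cole and Meier [LM], working with oriented manifolds, conjectured that $g$ is additive under connected sum and that exotic pairs have equal trisection genus (see also [T]). The additivity question for $\mathcal G$ goes back to Ferri and Gagliardi [FG].

Additivity is known for special classes. For $g$, these include the standard simply connected manifolds [ST]. For $\mathcal G$, they include the manifolds attaining the Basak–Casali bound [BC, Ba]. Infinitely many exotic pairs are known to have equal trisection genus [LM].

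Meier and Zupan [MZ] proved that all orientable genus two trisections are standard. Miller and Naylor [MN, §5] call a non-orientable genus two trisection *standard* if it is reducible or is the known trisection of $\mathbb{RP}^4$. They ask whether all are standard.

Cavicchioli and Meschiari [CM] characterised $\mathbb{RP}^4$ by regular genus up to topological homeomorphism. The PL characterisation in [BC] assumes a semi-simple crystallization and uses a census.

### New results

**Theorem 1.** *Consider a genus two trisection of a non-orientable 4-manifold $M$.*

*(a) It is reducible if and only if $\pi_1M$ is infinite. Otherwise $\pi_1M$ is cyclic of even order.*

*(b) If $\pi_1M=\mathbb Z/2$, it is diffeomorphic to the standard trisection of $\mathbb{RP}^4$.*

*(c) Every group $\mathbb Z/4j$, $j\ge1$, occurs as $\pi_1M$.*

So the answer to Miller and Naylor's question is no. In contrast with the orientable case, infinitely many manifolds have trisection genus two.

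**Theorem 2.** *If $M$ is non-orientable and $\pi_1M=\mathbb Z/2$, then $\mathcal G(M)=3$ if and only if $M$ is PL homeomorphic to $\mathbb{RP}^4$.*

**Corollary 3.** *Let $R$ be homeomorphic but not diffeomorphic to $\mathbb{RP}^4$, for example the Cappell–Shaneson manifold [CS, HKT]. Then*
$$g(R)\ge3>2=g(\mathbb{RP}^4),\qquad \mathcal G(R)\ge4>3=\mathcal G(\mathbb{RP}^4).$$
*Moreover, for some connected sum $Z$ of copies of $\mathbb{CP}^2$,*
$$g(R\#Z)<g(R)+g(Z),\qquad \mathcal G(R\#Z)<\mathcal G(R)+\mathcal G(Z).$$

These examples are non-orientable, and I do not decide the conjectures restricted to orientable manifolds. Exotic 4-spheres have recently been proposed; see [X] for conditional consequences. If that proposal is confirmed, it gives orientable counterexamples to additivity and homeomorphism invariance. Nothing here depends on it, and the existence of exotic spheres would not by itself give Theorems 1 and 2 or the bounds for $R$.

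### Method

Basak and Casali [BC] express the genus linearly in terms of $\chi(M)$ and counts that are each bounded below by the rank of $\pi_1M$. When their lower bound is attained, all these counts are forced.

We use this to prove rigidity. For a homotopy $\mathbb{RP}^4$ attaining either genus bound, the forced counts reduce the smooth structure to a 3-manifold with torus boundary and two slopes. We show that this 3-manifold is the twisted $I$-bundle over the torus.

For trisections we use waves, as in [HOT, MZ]. The idea of attaching a slope to a wave appears, for orientable manifolds, in Berge's work [Be].

## 2. Preliminaries

Let $N=S^2\tilde\times S^1$ be the non-orientable sphere bundle. If $M$ is non-orientable, so is every piece of a trisection of $M$ [ST, Proposition 5]. We use two theorems of [MN].

**(LP)** Every diffeomorphism of $\#^kN$ extends over $\natural^k(B^3\tilde\times S^1)$.

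**(W)** Every Heegaard splitting of $\#^kN$ is a stabilisation of the standard one, the double of a genus $k$ handlebody.

By (LP), three non-orientable handlebodies with common boundary, whose pairwise unions are connected sums of copies of $N$, determine a unique trisected 4-manifold. Its fundamental group is the quotient of $\pi_1\Sigma$ by the kernels of the three maps to the handlebody groups.

Let $m$ be the rank of $\pi_1M$. Each $\pi_1W_i$ surjects onto $\pi_1M$. Counting Euler characteristics gives the trisection form of the Basak–Casali bound, due to Chu and Tillmann [CT]:
$$g=\chi(M)-2+k_1+k_2+k_3\ \ge\ \chi(M)-2+3m.\tag{1}$$
If $\chi(M)=m=1$, then $g\ge2$, and equality forces $k_1=k_2=k_3=1$. The bound is attained by $\mathbb{RP}^4$ [ST, MN].

Let $\Lambda\subset L$ be lattices in $\mathbb R^2$, with $\Lambda$ of index two. The twisted $I$-bundle $X_0$ over the torus is the mapping cylinder of $\mathbb R^2/\Lambda\to\mathbb R^2/L$. Thus $H_1(\partial X_0)=\Lambda$ and $H_1(X_0)=L$. Call a basis $(\mu,\lambda)$ of $\Lambda$ *admissible* if the Dehn fillings $X_0(\mu)$ and $X_0(\lambda)$ both have first homology $\mathbb Z$.

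**Lemma 4.** *Any two admissible bases are related by a bundle automorphism of $X_0$ that preserves the fibre over $0$.*

*Proof.* The lattice $L$ is generated by $\Lambda$ and one of $\mu/2$, $\lambda/2$, $(\mu+\lambda)/2$. Admissibility says that $\mu$ and $\lambda$ are primitive in $L$, which excludes the first two. So the linear map taking one admissible basis to another preserves both $\Lambda$ and $L$. It induces the required automorphism. ∎

## 3. Waves and a coherent disc system

Fix a genus two trisection of a non-orientable manifold $M$.

### Reductions

Suppose first that the trisection is reducible. We may take the reducing curve to be separating: if it is not, band two parallel copies together along a dual curve. Each of $A,B,C$ then splits into two genus one handlebodies, and one summand of $\Sigma$ is a Klein bottle. Every solid Klein bottle induces the same quotient of the Klein bottle group, namely $H_1/\text{torsion}=\mathbb Z$. Hence $\pi_1M$ surjects onto $\mathbb Z$.

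**For the rest of this section, assume the trisection is irreducible.** Each $k_i$ is $1$ or $2$. By (W) there are non-separating curves $a,b,c\subset\Sigma$ such that:

- $a$ bounds discs in $B$ and $C$;
- $b$ bounds discs in $A$ and $C$;
- $c$ bounds discs in $A$ and $B$.

If $B\cup C=\#^2N$, this splitting is a double. Then $c$ also bounds a disc in $C$, contradicting irreducibility. By symmetry, all $k_i=1$.

Thus $B\cup C$ is the double of a solid Klein bottle, stabilised once. Choose $a$ to be the meridian of that solid Klein bottle.

Cutting $\Sigma$ along $a$ gives a twice-holed torus $F$, with boundary circles $a^+$ and $a^-$. Cap them off to obtain a torus $T$. Cutting $B$ and $C$ along the discs bounded by $a$ gives two solid tori with boundary $T$ and union $S^3$. Their respective meridians $\mu,\lambda$ form a basis of $H_1(T)$.

Co-orient $a$, and let $\varphi:H_1(\Sigma)\to\mathbb Z$ be intersection number with $a$. This represents the map $\pi_1\Sigma\to\pi_1(B\cup C)=\mathbb Z$.

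A *system* is a pair of disjoint discs that cut $A$ into a ball. Equivalently, their classes form a basis of $H_2(A,\Sigma;\mathbb Z/2)$. If a system has boundary curves $d_1,d_2$, then
$$\pi_1M=\mathbb Z/\big(\varphi(d_1),\varphi(d_2)\big).\tag{2}$$

Give $\Sigma$ a hyperbolic metric. All curves considered in this section are two-sided and non-separating, and we take them to be geodesics.

**Lemma 5.** *The boundary of every non-separating disc $D\subset A$ crosses $a$.*

*Proof.* Since $F$ is orientable and $\Sigma$ is not, the boundary of $F$ gives the relation $2[a]=0$ in $H_1(\Sigma)$. So $[a]=0$ in $H_1(A)=\mathbb Z^2$.

Suppose $\partial D$ does not cross $a$. After an isotopy, $a$ lies in the genus one handlebody obtained by cutting $A$ along $D$. The fundamental group of that handlebody injects into $H_1(A)$, so $a$ is null-homotopic in $A$. By Dehn's lemma, $a$ bounds a disc in $A$. This contradicts irreducibility. ∎

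### The slope of a curve

A *wave* of a curve $d$ is an arc of $d\cap F$ with both ends on $a^+$, or both on $a^-$. Call $d$ *coherent* if it has no wave. A coherent curve crosses $a$ exactly $|\varphi(d)|$ times.

Collapse the two caps of $T$ to points $p^\pm$. Each wave then becomes a simple loop in $T$.

**Lemma 6.**

*(i) If $d$ is not coherent, all its waves are essential in $T$ and have the same slope $s(d)$.*

*(ii) Disjoint non-coherent curves have the same slope.*

*(iii) The curves $b,c$ are not coherent, and $s(c)=\mu$, $s(b)=\lambda$.*

*Proof.* (i) The arcs of $d\cap F$ have equally many ends on $a^+$ and $a^-$. So if there is a wave at one circle, there is a wave at the other. Let $\omega^\pm$ be any waves at $a^\pm$. They give disjoint loops in $T$.

Suppose $\omega^+$ bounds a disc in $T$. If that disc misses $p^-$, then $\omega^+$ and an arc of $a^+$ bound a geodesic bigon in $F$, which is impossible. If the disc contains $p^-$, it contains $\omega^-$. Then $\omega^-$ bounds a disc missing $p^+$, and we get the same contradiction.

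So $\omega^+$ is essential, and likewise $\omega^-$. Disjoint essential loops on a torus are parallel, which proves (i).

(ii) A wave of one curve at $a^+$ and a wave of the other at $a^-$ give disjoint essential loops.

(iii) By Lemma 5, $c$ crosses $a$. Both curves bound discs in $B$, and we may assume these discs meet only in arcs. An outermost arc on the disc bounded by $c$ cuts off a subdisc that meets $c$ in a wave. The loop of this wave therefore bounds a disc in the solid torus obtained from $B$. It is essential by (i), so its slope is $\mu$. The same argument applies to $b$ in $C$. ∎

**Proposition 7.** *The handlebody $A$ has a system whose two boundary curves are both coherent.*

*Proof.* Call two systems *adjacent* if they can be isotoped to be disjoint. Any two systems $\mathcal D,\mathcal E$ are joined by a chain of adjacent systems. We recall the usual argument, which does not use orientability.

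Remove circles of intersection. Take an arc of $\mathcal D\cap\mathcal E$ that is outermost in $\mathcal E$. Surger the disc $D\in\mathcal D$ containing it along the outermost subdisc. The two resulting discs can be pushed off $\mathcal D$, and their mod 2 classes sum to $[D]$. So one of them forms a system with the other disc of $\mathcal D$. This system is adjacent to $\mathcal D$ and meets $\mathcal E$ in fewer arcs. Induction gives the chain.

Now suppose every system has a non-coherent boundary curve. Assign to each system the slope of such a curve. By Lemma 6(ii), this slope is well defined and agrees on adjacent systems. Hence it is constant.

But the discs bounded by $b$ and $c$ each extend to a system. By Lemma 6(iii), these two systems have the distinct slopes $\lambda$ and $\mu$. This is a contradiction. ∎

**Proof of Theorem 1(a).** We have seen that a reducible trisection has infinite $\pi_1M$. For an irreducible one, let $d_1,d_2$ bound the system of Proposition 7. By Lemma 5 and coherence, $\varphi(d_i)\neq0$. By (2), $\pi_1M$ is finite cyclic. Its order is even because $M$ is non-orientable. ∎

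## 4. Proof of Theorem 1(b)

Suppose $\pi_1M=\mathbb Z/2$. The trisection is irreducible by (a). Take $d_1,d_2$ from Proposition 7, oriented so that they cross $a$ positively.

**Step 1: the intersection numbers.** Cut $\Sigma$ along $d_1\cup d_2$ to get a four-holed sphere $\Pi$, and orient $\Pi$. Regard $A$ as a ball with two 1-handles dual to the system.

Consider the relation $[\partial\Pi]=0$ in $H_1(\Sigma)$. The two copies of $d_i$ cancel if the $i$-th handle preserves orientation, and they contribute $\pm2[d_i]$ otherwise. At least one handle reverses orientation, and both $\varphi(d_i)$ are positive. Applying $\varphi$ therefore shows that:

- both handles reverse orientation;
- $[\partial\Pi]=\pm(2[d_1]-2[d_2])$;
- $\varphi(d_1)=\varphi(d_2)$.

By (2), the common value is $2$. So $a$ meets each $d_i$ exactly twice.

**Step 2: the pair $(A,a)$ is unique.** The oriented boundary $\partial\Pi$ crosses a co-oriented proper arc positively at one end and negatively at the other. By Step 1, each of the four arcs of $a\cap\Pi$ therefore joins a copy of $d_1$ to a copy of $d_2$.

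So $a$ meets $d_1$ and $d_2$ alternately. Since $[a]=0$ in $H_1(A)$, it reads the word $x_1x_2x_1^{-1}x_2^{-1}$ in suitably oriented dual generators.

The four arcs thus join the holes in a square, in the order $d_1^+,d_2^+,d_1^-,d_2^-$. This configuration in $\Pi$ is unique up to homeomorphism.

Each gluing $d_i^+\to d_i^-$ is determined up to isotopy by how it matches the two marked points and whether it preserves orientation. The word fixes the matching. The fact that the handle reverses orientation fixes the rest. Hence $(\Sigma,a,d_1,d_2)$ is unique up to diffeomorphism, and so is $(A,a)$.

**Step 3: a model.** Let $S$ be a once-holed torus, viewed as a disc with two bands. Let $E\to S$ be the $I$-bundle twisted along both bands. Let $a_0$ be the core of the annulus over $\partial S$.

The discs over the co-cores of the bands form a system for $E$. Both handles reverse orientation, and $a_0$ reads the commutator. Step 2 gives $(A,a)\cong(E,a_0)$.

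Attaching a 2-handle to $A$ along $a$ therefore produces $X_0$. The 2-handle is a neighbourhood $\nu$ of an $I$-fibre, and $\partial X_0=T$. Let $V_\mu,V_\lambda$ be the solid tori bounded by $T$ with meridians $\mu,\lambda$. Then
$$A=\overline{X_0\setminus\nu},\qquad B=V_\mu\cup\nu,\qquad C=V_\lambda\cup\nu.$$

Both $X_0(\mu)=A\cup B$ and $X_0(\lambda)=A\cup C$ are copies of $N$, so $(\mu,\lambda)$ is admissible. By Lemma 4, the triple $(A,B,C)$ is unique up to diffeomorphism. By (LP), so is the trisection. Since $\mathbb{RP}^4$ has a genus two trisection, this is that trisection. ∎

## 5. Proof of Theorem 1(c)

Let $k=2j$, and keep the model $(E,a_0)$. Put $x=x_1$ and $y=x_1x_2$. Then $\pi_1X_0$ is free abelian on $x,y$, and $\pi_1(\partial X_0)=\langle x^2,y\rangle$.

Represent $y$ by a simple closed curve in $S$ running once over each band. The bundle is trivial over this curve, so it lifts to a curve $\tilde y\subset\partial E\setminus a_0$.

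Glue a solid torus $U$ to $E$, identifying an annular neighbourhood of $\tilde y$ with an annulus in $\partial U$ whose core runs $k$ times longitudinally and once meridionally. Since $\tilde y$ meets a disc of $E$ exactly once, the result is a genus two handlebody $A$. It is non-orientable because it contains $E$.

Let $X$ be $A$ with a 2-handle $\nu$ attached along $a_0$. Then $X=X_0\cup U$, and
$$\pi_1X=\langle x,z\mid [x,z^k]\rangle,$$
where $z$ generates $\pi_1U$ and $y=z^{\pm k}$.

The torus $\partial X$ is obtained from $\partial X_0$ by replacing the gluing annulus with its complement in $\partial U$. The loop $x^2$ crosses the gluing annulus once. Reroute that crossing through the complementary annulus, so that the old and new arcs together form a longitude of $U$. With $z$ suitably oriented, this shows that $\pi_1(\partial X)$ has basis $z^k,\ x^2z$. It therefore also has basis
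$$\mu=x^2z,\qquad\lambda=x^2z^{k+1}.$$

Clearly $\pi_1X(\mu)=\mathbb Z$. In $\pi_1X(\lambda)$ we have $z=x^{-2}z^{-k}$, which commutes with $x$. So this group is $\mathbb Z^2/\langle(2,k+1)\rangle$, which is $\mathbb Z$ because $k$ is even.

A closed non-orientable 3-manifold with fundamental group $\mathbb Z$ is $N$, by [H, Chapter 5] and the 3-dimensional Poincaré conjecture, proved by Perelman. So both fillings are $N$.

Set $B=V_\mu\cup\nu$ and $C=V_\lambda\cup\nu$, where $V_\mu,V_\lambda$ are the filling solid tori. Then $A\cup B\cong A\cup C\cong N$. The manifold $B\cup C$ is obtained from $V_\mu\cup V_\lambda=S^3$ by removing two balls and attaching $S^2\times I$. It is non-orientable, so it too is $N$.

Hence $(A,B,C)$ defines a genus two trisection of a non-orientable manifold $M$, with
$$\pi_1M=\mathbb Z^2/\langle(2,1),(2,k+1)\rangle=\mathbb Z/2k=\mathbb Z/4j.\qquad∎$$

## 6. Proof of Theorem 2

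A crystallization of $M$ is dual to a pseudo-triangulation $K$ with five vertices $v_i$, $i\in\mathbb Z/5$, in which every 4-simplex contains all five vertices. Let $K$ have $2p$ four-simplices. Let $f_J$ count the simplices whose vertex set is indexed by $J$.

The genus $\rho$ associated with this cyclic order is defined by
$$2-2\rho=\sum_i f_{i,i+1,i+2}-3p.$$
The regular genus $\mathcal G(M)$ is the minimum of $\rho$ over all $K$ and all cyclic orders. By [BC], $\mathcal G(\mathbb{RP}^4)=3$.

### Step 1: the Basak–Casali count

We need the equality case of the bound in [BC], which is due to Basak [Ba]. Here is a short derivation. Put
$$e=\sum_i f_{i,i+1},\quad e'=\sum_i f_{i,i+2},\quad t=\sum_i f_{i,i+1,i+2},\quad t'=\sum_i f_{i,i+1,i+3}.$$
Edge links are 2-spheres, so $\sum_{l\ne i,j}f_{ijl}=2f_{ij}+p$. Summing over the two types of pairs gives
$$2t+t'=2e+5p,\qquad t+2t'=2e'+5p.$$
Also $\chi(M)=5-e-e'+t+t'-3p$. Eliminating $e$ and $t'$ yields
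$$\rho=2\chi(M)-4+\sum_i(f_{i,i+2}-1)\ \ge\ 2\chi(M)-4+5m.\tag{3}$$
For the inequality, let $K_{ij}$ be the graph spanned by $v_i,v_j$. It has rank $f_{ij}-1$. It is a deformation retract of the complement of a 2-complex in $M$, so $\pi_1K_{ij}\to\pi_1M$ is onto.

Now let $M$ be non-orientable with $\pi_1M=\mathbb Z/2$. Its rational Betti numbers $b_1,b_3,b_4$ vanish, so $\chi(M)\ge1$ and $\rho\ge3$. **Assume $\rho=3$.** Then $\chi(M)=1$ and $f_{i,i+2}=2$ for every $i$.

### Step 2: a decomposition of $M$

We use the construction of [BHRT, CC]. Sum the barycentric coordinates over the three groups $\{v_0\}$, $\{v_1,v_3\}$, $\{v_2,v_4\}$. Let $W_0,W,W'$ be the regions where the respective sums are largest. They are regular neighbourhoods of $v_0$, $K_{13}$ and $K_{24}$.

Thus $W_0$ is a ball. The graphs $K_{13}$ and $K_{24}$ are circles with two edges, and each carries $\pi_1M$. So $W\cong W'\cong B^3\tilde\times S^1$. Put
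$$V=W_0\cap W,\qquad V'=W_0\cap W',\qquad X=W\cap W',$$
and let $T$ be their common boundary.

In $\partial W_0\cong\operatorname{lk}(v_0)$, the piece $V$ is a regular neighbourhood of a connected bipartite graph $G$. The vertices of $G$ correspond to the edges of $K$ of types $01$ and $03$. Its edges correspond to the triangles of type $013$. The same description holds for $V'$, with types $02$, $04$ and $024$.

So $T$ is a Heegaard surface of $S^3$. Inclusion–exclusion gives $\chi(M)=1-\chi(T)/2$, so $T$ is a torus. The meridians $\mu,\lambda$ of $V,V'$ form a basis of $H_1(T)$, and
$$X(\mu)=\partial W\cong N,\qquad X(\lambda)=\partial W'\cong N.$$

### Step 3: two annuli in $X$

The unique cycle $\kappa$ of $G$ is a core of $V$. Since $G$ is bipartite and $f_{03}=2$, this cycle has at most four edges.

The manifold $M$ is obtained from $W$ by attaching the 2-handle $W_0$ along $\kappa$, followed by a 3-handle and a 4-handle. Hence $\kappa$ represents $\pm2$ in $\pi_1W=\mathbb Z$.

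The natural projection $\partial W\to K_{13}$ maps each edge of $G$ homeomorphically onto an edge of $K_{13}$. So $\kappa$ has exactly four edges and runs twice around $K_{13}$ without turning back.

The preimage in $\partial W$ of the midpoint of an edge of $K_{13}$ is a copy of the link of that edge. It is therefore a 2-sphere, and $\kappa$ crosses it exactly twice, in the same direction.

Since $X$ is the exterior of $\kappa$, it contains a co-oriented annulus $P$ whose boundary consists of two coherently co-oriented curves of slope $\mu$. The same argument, using $f_{02}=2$, gives such an annulus $P'$ of slope $\lambda$.

### Step 4: $X\cong X_0$

The manifold $X$ is irreducible. Indeed, a sphere in $N$ that misses $\kappa$ is separating, so it bounds a ball, and that ball cannot contain $\kappa$. Also $X$ contains no two-sided projective plane, because $N$ contains none.

Intersection numbers with $P$ and $P'$ show that $H_1(T)\to H_1(X)$ is injective. So $T$ is incompressible, $X$ is aspherical, and $b_1(X)\ge2$.

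An arc in $P$ joining its two boundary circles is not homotopic into $T$ relative to its ends. To see this, push the arc to the positive side of $P$. It now misses $P$, but its ends lie in different components of $T\setminus\partial P$. So any path in $T$ between them meets $P$ an odd number of times.

On the other hand, an arc in $P$ with both ends on one boundary circle is homotopic into $T$. Both statements also hold for $P'$.

Make $P$ and $P'$ transverse, with $|\partial P\cap\partial P'|=4$, and let $\gamma$ be an arc of $P\cap P'$. Its two ends lie on different circles of $\partial P$ or on different circles of $\partial P'$. So $\gamma$ is not homotopic into $T$. It therefore joins the two boundary circles of *both* annuli.

At each end of $\gamma$, the circles of $\partial P$ and $\partial P'$ through that point generate $\pi_1T$. The annuli carry one pair of circles to the other along $\gamma$. Closing $\gamma$ by a path in $T$ thus gives an element of $\pi_1X\setminus\pi_1T$ that normalises $\pi_1T$.

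Let $\hat X$ be the cover corresponding to $\pi_1T$, and let $T_0$ be the base lift of $T$. The normalising element gives a nontrivial deck transformation. It moves $T_0$ to a different boundary torus $T_1$.

Both inclusions $T_i\subset\hat X$ are homotopy equivalences. Hence $T_0\cup T_1$ bounds a finite mod 2 chain. Since $\hat X$ is connected, that chain is all of $\hat X$. So $\hat X$ is compact with boundary $T_0\cup T_1$, and $\pi_1T$ has index two in $\pi_1X$.

A compact $P^2$-irreducible 3-manifold with a closed incompressible boundary component whose group has index two is a twisted $I$-bundle [H, Theorem 10.5]. The base here is a torus or a Klein bottle, and $b_1(X)\ge2$ excludes the Klein bottle. So $X\cong X_0$.

### Step 5: conclusion

The basis $(\mu,\lambda)$ is admissible. Steps 1–4 also apply to $\mathbb{RP}^4$. By Lemma 4, the pieces $X$ of the two decompositions are PL homeomorphic by a map that matches the slopes. This map extends over $V$ and $V'$. It then extends over $W$ and $W'$ by (LP), and over $W_0$ by coning. Hence $M\cong\mathbb{RP}^4$. ∎

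## 7. Proof of Corollary 3

By (1) and Theorem 1(b), $g(R)\ge3$. By (3) and Theorem 2, $\mathcal G(R)\ge4$.

Gompf [G] proved that homeomorphic compact non-orientable smooth 4-manifolds become diffeomorphic after connected sum with enough copies of $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$. The orientations of these summands do not matter in a non-orientable manifold. So $R\#Z\cong\mathbb{RP}^4\#Z$ for some $Z=\#^r\mathbb{CP}^2$.

We have $g(Z)=r$ and $\mathcal G(Z)=2r$ [ST, BC]. Subadditivity, together with (1) and (3), gives
$$g(R\#Z)=r+2<r+3\le g(R)+g(Z),$$
$$\mathcal G(R\#Z)=2r+3<2r+4\le\mathcal G(R)+\mathcal G(Z).\qquad∎$$
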